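\documentclass[11pt]{amsart}
\usepackage{amssymb}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\R{{\mathbf R}}
\def\CC{{\mathbf C}}
\def\F{{\mathbf F}}
\def\PP{{\mathbf P}}
\def\cC{{\mathcal C}}
\def\Fbar{\overline{\F}_p}
\def\Qlbar{\overline{\Q}_{\ell}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\Aut{\mathrm{Aut}}
\def\NS{\mathrm{NS}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exs}[thm]{Examples}
\newtheorem{rem}[thm]{Remark}

\title[Hyperelliptic jacobians with complex multiplication]
{Hyperelliptic jacobians with complex multiplication and rigidity in
positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
In this note we show that in characteristic $p>0$ the jacobian $J(C)$ of
a hyperelliptic curve $C$ has complex multiplication only for one of two
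obvious reasons: either $C$ is defined over a finite field, or $J(C)$ is
supersingular. Nothing is assumed about $p$, the genus, or the Galois
action on the Weierstrass points.

This follows from a more precise result. We determine all abelian
varieties $A$ in which a generating hyperelliptic curve can move other
than by translations. They are exactly the {\sl supersingular} abelian
varieties of dimension at least $2$.

Let us recall the earlier work. Zarhin \cite{Z1} proved that if $p\ne 2$
and $f$ has degree $n\ge 5$ and symmetric or alternating Galois group,
then the jacobian of $y^2=f(x)$ either has endomorphism ring $\Z$ or is
supersingular. He went on to exclude the second possibility in almost all
cases \cite{Z2}, \cite{Z3}. In these papers supersingularity appears as
the only exception because the Galois group is very big. For an arbitrary
curve, Grothendieck's theorem \cite{OortCM} says only that a jacobian with
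complex multiplication is {\sl isogenous} to an abelian variety over a
finite field. The isogeny may be inseparable, and the curve may have
moduli.

In characteristic $0$ the rigidity of hyperelliptic curves in abelian
varieties is a theorem of Pirola \cite{Pirola}; see also Xiao \cite{Xiao}.
Moret-Bailly's pencils \cite{MB} show that it is false in characteristic
$p$. Oort and de Jong \cite{OJ} studied hyperelliptic curves in abelian
varieties in arbitrary characteristic, where the infinitesimal argument for
rigidity needs an additional hypothesis on the map from the curve. When $A$
is a surface and $p$ is odd, our result amounts to the known fact that its
Kummer surface is uniruled if and only if $A$ is supersingular (see Shioda
\cite{Sh2}).

Our proof keeps Pirola's idea that a family of hyperelliptic curves is a
double cover of a ruled surface. As in Shioda's work \cite{Sh1}, we use
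$\ell$-adic cohomology in place of $2$-forms, so that inseparability plays
no role. The remaining step is to combine the eigenvalues of Frobenius with
the Hodge index theorem.

As an application, we show that if $y^2=f(x)$ is not defined over a finite
field and $\Gal(f)$ is merely {\sl primitive}, then every factor of its
jacobian with complex multiplication is supersingular. We also treat
superelliptic and Artin--Schreier curves. Our results reduce the
description of hyperelliptic jacobians with complex multiplication to the
supersingular case. We do not classify the supersingular families, nor do
we bound their dimension.

\section{Main results}
\label{mainr}
In what follows $k\subset K$ are algebraically closed fields of
characteristic $p>0$; the case $p=2$ is allowed. A curve over $K$ is
{\sl defined over $k$} if it is obtained by base change from $k$, and
similarly for a subvariety of $A_K$, where $A$ is an abelian variety over
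$k$. An abelian variety $B$ has {\sl complex multiplication} if
$\End^0(B)=\End(B)\otimes\Q$ contains a commutative semisimple algebra of
dimension $2\dim(B)$. By theorems of Tate \cite{Tate} and Grothendieck
\cite{OortCM}, this holds if and only if $B$ is isogenous to an abelian
variety defined over $\Fbar$. We call $B$ {\sl supersingular} if all its
Newton slopes are $1/2$. Equivalently, $B$ is isogenous to a power of a
supersingular elliptic curve. The zero abelian variety is supersingular.

A {\sl hyperelliptic curve} is a smooth projective connected curve $C$ of
genus $g\ge2$ with an involution $\iota$ such that $C/\iota\cong\PP^1$. A
morphism $\varphi$ from $C$ to an abelian variety is {\sl generating} if
the induced homomorphism $\varphi_*$ from $J(C)$ is surjective. It is
{\sl odd} if $\varphi\circ\iota=-\varphi$. The sum
$\varphi+\varphi\circ\iota$ factors through $\PP^1$ and so is constant.
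Hence every $\varphi$ becomes odd after a translation.

\begin{thm}
\label{main}
Let $A$ be an abelian variety over $k$ that is not supersingular. Let $C$
be a hyperelliptic curve over $K$ and $\varphi:C\to A_K$ an odd generating
morphism. Then the curve $\varphi(C)\subset A_K$ is defined over $k$.
\end{thm}

Here $A$ may have supersingular factors and any $p$-rank, the genus of $C$
is arbitrary, and $\varphi$ may be ramified or inseparable.

Among all surjective homomorphisms $J(C)\to A_K$ with $A$ defined over $k$,
choose one for which $\dim(A)$ is maximal. We call $A$ the {\sl constant
part} of $J(C)$. It is unique up to isogeny (Remark \ref{chow}).

\begin{thm}
\label{cm}
Let $C$ be a hyperelliptic curve of genus $g$ over $K$.
\begin{enumerate}
\item[(a)]
Suppose that $C$ is not defined over $k$ and that the constant part $A$ of
$J(C)$ is not supersingular. Then $C$ covers a curve $C_0$ defined over $k$
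whose jacobian is isogenous to $A$, and
$$\dim(A)\le (g+1)/2.$$
\item[(b)]
$J(C)$ has complex multiplication if and only if $C$ is defined over a
finite field or $J(C)$ is supersingular.
\end{enumerate}
\end{thm}

Part (a) extends Xiao's theorem on irregular hyperelliptic fibrations
\cite{Xiao} to positive characteristic.

\begin{thm}
\label{prim}
Let $F$ be a field of odd characteristic $p$ with algebraic closure $K$.
Let $f\in F[x]$ be a separable polynomial of degree $n\ge5$ whose Galois
group acts primitively on its roots. Suppose that the curve $C:y^2=f(x)$
over $K$ is not defined over a finite field. Then every abelian subvariety
of $J(C)$ with complex multiplication is supersingular.
\end{thm}

\begin{thm}
\label{cyc}
Let $N$ be an odd prime, possibly equal to $p$. Let $C$ be a smooth
projective connected curve of genus $\ge2$ over $K$ with an automorphism
$\delta$ of order $N$ such that $C/\langle\delta\rangle\cong\PP^1$. Suppose
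that $J(C)$ has complex multiplication and that $C$ is not defined over a
finite field. Then the center of $\End^0(J(C))$ is a subfield of
$\Q[\delta]\cong\Q(\zeta_N)$.

In particular, $J(C)$ is isogenous to a power of a simple abelian variety.
It is supersingular if $N=p$ or if $p$ has even order modulo $N$.
\end{thm}

\begin{exs}
\label{ex}
In the first three examples $t$ is an element of $K\setminus k$ and $h\ge2$
is an integer.
\begin{enumerate}
\item
Let $N\ne p$ be a prime and let $C$ be the curve
$$y^N=x^{p^h}+tx^p+x.$$
The roots of the right-hand side form an $\F_p$-vector space $V$, which
acts on $C$ by translations of $x$ with rational quotient. The quotient by
any hyperplane of $V$ is isomorphic to $C_1:y^N=z^p-z$. Hence $J(C)$ is
isogenous to a power of $J(C_1)$ and has complex multiplication.

If $C$ were defined over $k$, then the cross-ratios of the branch set
$V\cup\{\infty\}$ would lie in $k$, and so would the ratios of the nonzero
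roots. The product of these roots is $\pm1$. We would get $V\subset k$ and
$t\in k$. So $C$ is not defined over $k$.

For $N=2$ the curve $C_1$ is a quotient of the Hermitian curve, and $J(C)$
is supersingular. For $N\ge3$ and $p\equiv1\pmod N$ its slopes are
$1/N,\dots,(N-1)/N$, by Stickelberger's theorem on Gauss sums. Thus one
cannot always conclude supersingularity in Theorem \ref{cyc}.

\item
Let $p=2$. The hyperelliptic curve $y^2+y=x^{2^h+1}+tx^3$ is supersingular
\cite{GV}. Modulo polynomials of the form $r^2+r$, a substitution
$x\mapsto ax+b$ turns the right-hand side into
$$a^{2^h+1}x^{2^h+1}+ta^3x^3+cx$$
for some $c\in K$. A representative with only odd exponents is unique, and
the first two coefficients cannot both lie in $k$. So the curve is not
defined over $k$.

\item
The conclusion of Theorem \ref{main} fails for {\sl every} supersingular
$A$ of dimension $d\ge2$. Indeed, (1) and (2) give a supersingular
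hyperelliptic curve $C$ of genus $g\ge d$ that is not defined over $k$.
Choose a supersingular elliptic curve $E$ over $k$ and an odd morphism
$C\to E_K^g$ that induces an isogeny from $J(C)$. By Remark \ref{genus}
below, its image is not defined over $k$. So the smallest $k$-subvariety of
$E^g$ containing the image has dimension $\ge2$, and it maps onto the
product of some two factors. Now project to $d$ factors that include these
two, and apply an isogeny $E^d\to A$.

\item
Theorem \ref{cm}(b) is false for plane quartics. There is a simple abelian
threefold over $\Fbar$ of $p$-rank $1$ \cite{LO}, and after an isogeny it is
principally polarized. It lies on a one-dimensional isogeny leaf in the
moduli space \cite{OortFol}. The generic point of the leaf is the jacobian
of a smooth curve \cite{OU}. This jacobian has complex multiplication and
is not supersingular, but the curve is not defined over a finite field.
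\end{enumerate}
\end{exs}

\begin{rem}
\label{chow}
By Chow's theorem \cite{Conrad}, if $A$ and $A'$ are abelian varieties over
$k$, then all abelian subvarieties of $A_K$ and all homomorphisms
$A_K\to A'_K$ are defined over $k$. Let $u:J(C)\to A_K$ define the constant
part, and let $Y$ be the reduced identity component of $\ker(u)$. Then every
homomorphism $u':J(C)\to A'_K$ vanishes on $Y$. Otherwise the image of
$(u,u')$ would be a quotient of $J(C)$ of larger dimension defined over $k$.
So $Y$ does not depend on the choice of $u$.
\end{rem}

\begin{rem}
\label{genus}
Let $C$ be a smooth projective curve of genus $g\ge2$ over $K$ that is not
defined over $k$. Suppose that $C$ covers a smooth projective curve $C_0$ of
genus $g_0$ that is defined over $k$. The covering is not purely
inseparable, since otherwise $C$ would be a Frobenius twist of $C_0$. So its
separable degree is at least $2$, and Hurwitz's formula gives
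$$g_0\le(g+1)/2<g.$$
In particular, if $\varphi:C\to A_K$ induces an isogeny from $J(C)$, then
$\varphi(C)$ is not defined over $k$, because its normalization has genus
at least $\dim(A)=g$.
\end{rem}

Theorems \ref{main}--\ref{cyc} are reduced to two lemmas in the next
Section.

\section{Proofs of the main results}
\label{proofs}
Let $N$ be a prime and $A$ an abelian variety over $k$ with an automorphism
$\delta$ such that $\delta^N=1$. A {\sl moving family of degree $N$ in $A$}
consists of the following data over $k$.
\begin{enumerate}
\item[(i)]
A smooth connected affine curve $U$ and a smooth projective morphism
$\cC\to U$ whose fibers are connected curves of genus $\ge2$.
\item[(ii)]
A $U$-automorphism $\delta$ of $\cC$ that has order $N$ on every fiber, and
a $\delta$-invariant finite flat $U$-morphism $x:\cC\to\PP^1\times U$ of
degree $N$.
\item[(iii)]
A $\delta$-equivariant morphism $\varphi:\cC\to A$ that is generating on
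every fiber and whose image has dimension $2$.
\end{enumerate}
Since $\PP^1\times U$ is normal, $x$ identifies it with
$\cC/\langle\delta\rangle$. We call the family {\sl full} if the genus of
the fibers is $\dim(A)$.

Suppose that $C$ is a curve of genus $\ge2$ over $K$ with an automorphism
$\delta$ of order $N$ and quotient $\PP^1$. Suppose that
$\varphi:C\to A_K$ is an equivariant generating morphism whose image is not
defined over $k$. We claim that there is then a moving family of degree $N$
in $A$, with fibers of the same genus as $C$.

Indeed, $C$, $\delta$, the quotient map and $\varphi$ spread out over an
irreducible affine $k$-variety $S$. After shrinking $S$, we may assume that
the family $\cC_S\to S$ is smooth and projective with connected fibers,
that it satisfies (ii), and that $\varphi$ is generating on every fiber. The
closure $\Gamma$ of $\varphi(\cC_S)$ in $A$ is irreducible. If it were a
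curve, we would have $\varphi(C)=\Gamma_K$. So $\dim(\Gamma)\ge2$, and there
are two points of $S(k)$ whose fibers have different images in $A$. Join
them by an irreducible curve in $S$, and pull the family back to the
normalization $U$ of this curve. This proves the claim.

The theorems follow from the next two statements.

\begin{lem}
\label{two}
Let $A$ be an abelian variety over $k$ and $\delta=-1$. If there is a moving
family of degree $2$ in $A$, then $A$ is supersingular.
\end{lem}

\begin{lem}
\label{odd}
Let $k=\Fbar$ and let $N$ be odd. If there is a full moving family of degree
$N$ in $A$, then the Frobenius endomorphism of $A$ over a sufficiently large
finite field lies in $\Q[\delta]$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}]
If $\varphi(C)$ is not defined over $k$, then there is a moving family of
degree $2$ in $A$ with $\delta=-1$. This contradicts Lemma \ref{two}.
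\end{proof}

\begin{proof}[Proof of Theorem \ref{cm}]
(a) Let $u:J(C)\to A_K$ define the constant part, and let $P_0$ be a fixed
point of $\iota$. The morphism $\varphi(P)=u(P-P_0)$ is odd and generating.
By Theorem \ref{main}, the normalization $C_0$ of $\varphi(C)$ is defined
over $k$. We get surjections
$$J(C)\to J(C_0)_K\to A_K.$$
The second one is an isogeny, because $\dim(A)$ is maximal. The inequality
follows from Remark \ref{genus}.

(b) Take $k=\Fbar$. Then $J(C)$ has complex multiplication if and only if
its constant part has dimension $g$. This holds if $C$ is defined over $k$
or $J(C)$ is supersingular. The converse follows from (a), because
$g>(g+1)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prim}]
Take $k=\Fbar$, and let $u$, $A$, $Y$ be as in Remark \ref{chow}. An abelian
subvariety of $J(C)$ with complex multiplication is isogenous to a factor
of $A_K$. So it suffices to show that $A$ is supersingular. Suppose that it
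is not.

We may assume that the isogeny $J(C)/Y\to A_K$ has odd degree. Indeed, it
is the composition of an isogeny of odd degree and an isogeny $B\to A_K$ of
$2$-power degree. Then $B$ is a quotient of $A_K$ by a subgroup of
$2$-power order, so $B$ is defined over $k$, and we replace $A$ by it.

For a root $a$ of $f$ put $P_a=(a,0)$. Call two roots $a$, $b$ equivalent if
the class of $P_a-P_b$ lies in $Y$. The group $\Aut(K/F)$ preserves $k$, and
hence preserves $Y$ by Remark \ref{chow}. So this equivalence relation is
$\Gal(f)$-invariant. The classes of the $P_a-P_b$ generate the $2$-torsion
of $J(C)$, and $Y\ne J(C)$. Hence not all roots are equivalent. By
primitivity, no two distinct roots are equivalent. Since $J(C)/Y\to A_K$ has
odd degree, $u(P_a-P_b)\ne0$ for $a\ne b$.

Let $C\to C_0$ be the covering from the previous proof, and $g_0$ the genus
of $C_0$. Multiplication by $-1$ induces a nontrivial involution of $C_0$.
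Its quotient is dominated by $C/\iota$ and so is rational. Therefore this
involution has $2g_0+2$ fixed points. The $n$ points $P_a$ map to distinct
fixed points. So $2g+1\le n\le2g_0+2$, where $g$ is the genus of $C$. This
gives $g\le g_0$, contrary to Remark \ref{genus}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cyc}]
Take $k=\Fbar$ and choose an isogeny $v:J(C)\to B_K$ with $B$ defined over
$k$. The image of
$$u=(v,v\delta,\dots,v\delta^{N-1}):J(C)\to B_K^N$$
has the form $A_K$ with $A\subset B^N$, by Remark \ref{chow}. The cyclic
shift of coordinates restricts to an automorphism $\delta$ of $A$, and
$u:J(C)\to A_K$ is an equivariant isogeny.

Since $C/\langle\delta\rangle$ is rational, $1+\delta+\dots+\delta^{N-1}=0$
on $J(C)$. So $\Q[\delta]\cong\Q(\zeta_N)$, and $1-\delta$ is an isogeny.
The morphism $\varphi(P)=u(P-\delta P)$ is equivariant, and
$\varphi_*=u(1-\delta)$ is an isogeny. By Remark \ref{genus}, $\varphi(C)$
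is not defined over $k$. Hence there is a full moving family of degree $N$
in $A$.

By Lemma \ref{odd}, the Frobenius endomorphism $\pi$ of $A$ over some $\F_q$
lies in $\Q[\delta]$. Replacing $\pi$ by a power, we may assume that all
endomorphisms of $A$ are defined over $\F_q$. Then the center of
$\End^0(J(C))=\End^0(A)$ is $\Q[\pi]$ \cite{Tate}. If $N=p$ or $p$ has even
order modulo $N$, then complex conjugation fixes every prime of
$\Q(\zeta_N)$ above $p$. Since $\pi\bar\pi=q$, all slopes of $A$ are then
$1/2$.
\end{proof}

Lemma \ref{two} is proved in Section \ref{cup}, and Lemma \ref{odd} in
Section \ref{fib}.

\section{Cup products}
\label{cup}
Consider a moving family of prime degree $N$ over $k=\Fbar$. Let $X$ be a
smooth projective surface that contains $\cC$ as an open subset. A rational
map from a smooth variety to an abelian variety is regular, so $\varphi$
extends to $X$. It is generically finite onto its image.

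Choose a finite field $\F_q$, with $q$ a square, over which the family, $A$,
$\delta$, $X$ and every irreducible component of $X\setminus\cC$ are
defined. Fix a prime $\ell\ne p$. All cohomology groups are taken over $k$
with coefficients in $\Qlbar$. We omit Tate twists, so that Frobenius
multiplies the class of a divisor defined over $\F_q$ by $q$.

The automorphism $\delta$ and the Frobenius endomorphism $\pi$ of $A$
commute and act semisimply on $H=H^1(A)$. So
$$H=\bigoplus_{\chi,\alpha}H_{\chi,\alpha},$$
where $\delta$ acts on $H_{\chi,\alpha}$ as $\chi$ and $\pi$ acts as
$\alpha$. Recall also that $H^2(A)=\Lambda^2H$.

\begin{lem}
\label{van}
Let $e\in H_{\chi,\alpha}$ and $e'\in H_{\chi^{-1},\beta}$. If
$\alpha\beta\ne q$, then $\varphi^*(e\cup e')=0$ in $H^2(X)$.
\end{lem}

\begin{proof}
Frobenius multiplies the class $c=\varphi^*(e\cup e')$ by $\alpha\beta$. The
restriction of $c$ to $\cC$ is $\delta$-invariant. Since $x$ is finite and
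is the quotient map for $\langle\delta\rangle$, we have
$(x_*\Qlbar)^{\delta}=\Qlbar$. As $H^1(\PP^1)=0$ and $H^2(U)=0$, this gives
$$H^2(\cC)^{\delta}=H^2(\PP^1\times U)=H^2(\PP^1).$$
Frobenius acts on this line as $q$. Hence $c$ restricts to zero on $\cC$.

The kernel of $H^2(X)\to H^2(\cC)$ is spanned by the classes of the curves in
$X\setminus\cC$. Frobenius acts on it as $q$ too. Hence $c=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{two}]
Suppose that $A$ is not supersingular.

We first reduce to the case $k=\Fbar$. The abelian variety and the family
are defined over a finitely generated $\F_p$-subalgebra $R$ of $k$.
Conditions (i)--(iii) hold for the geometric fibers over a dense open subset
of $\mathrm{Spec}(R)$. (For the dimension of the image, use that $\varphi$
is quasi-finite on a nonempty open subset of $\cC$.) The Newton polygon of
$A$ is also constant on a dense open subset (\cite{Katz}, Th. 2.3.1). So we
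may specialize to a closed point.

Now let $k=\Fbar$, and keep the notation above. Since $\delta=-1$, the only
$\chi$ that occurs is $-1$. So Lemma \ref{van} applies to any two
eigenvectors of $\pi$.

As $A$ is not supersingular, it has an $\F_q$-simple quotient $B$ with a
Frobenius eigenvalue different from the integers $\pm\sqrt q$. The
eigenvalues of $B$ are conjugate over $\Q$, so each of them satisfies
$\alpha\ne q/\alpha$. We view $H^1(B)$ as a subspace of $H$. Let $L$ be an
ample divisor on $B$ defined over $\F_q$, and let $M$ be an ample divisor on
$A$. Write $D$ and $D'$ for the pullbacks of their classes to $X$.

Frobenius multiplies the class of $L$ in $\Lambda^2H^1(B)$ by $q$. So this
class is a sum of products $e\cup e'$, where $e$ and $e'$ are eigenvectors
with eigenvalues $\alpha$ and $q/\alpha$. Let $e''\in H$ be any eigenvector,
with eigenvalue $\beta$. Since $\alpha\ne q/\alpha$, at least one of the
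numbers $\alpha\beta$ and $(q/\alpha)\beta$ differs from $q$. By
Lemma \ref{van}, one of $\varphi^*(e\cup e'')$ and $\varphi^*(e'\cup e'')$
vanishes. In either case
$$\varphi^*(e\cup e'\cup e'')=0.$$
Thus the class of $D$ has zero cup product with $\varphi^*H$, and therefore
with $\varphi^*H^2(A)$. In particular,
$$D\cdot D'=0,\qquad D\cdot D=0.$$
On the other hand, $D'\cdot D'>0$, because $\varphi$ is generically finite.
By the Hodge index theorem, $D$ is numerically trivial. But a fiber of
$\cC\to U$ generates $B$, so $D$ has positive degree on it. This
contradiction proves the lemma.
\end{proof}

\section{Reducible fibers}
\label{fib}
\begin{proof}[Proof of Lemma \ref{odd}]
Let $\bar U$ be the smooth completion of $U$. After replacing $U$ by a finite
cover, we may assume that the minimal regular model $X\to\bar U$ of the
generic fiber is semistable \cite{DM}. It contains $\cC$, and $\delta$
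extends to it. We use the notation of Section \ref{cup} for this $X$, and we
write $\Phi$ for the class of a fiber. Fix an isomorphism $\Qlbar\cong\CC$.
Then $\bar\chi=\chi^{-1}$ and $\bar\alpha=q/\alpha$ for every pair
$(\chi,\alpha)$ that occurs in $H$. Each such $\chi$ is a primitive $N$th
root of unity, so $\chi\ne\bar\chi$.

Since the family is full, the jacobian of the generic fiber is isogenous to
a constant abelian variety and has good reduction everywhere. So every
fiber $X_s$ is a tree of smooth curves, and the spaces $H^1(X_s)$ form a
lisse sheaf on $\bar U$. The map from the constant sheaf $H$ to this sheaf
is an isomorphism over $U$, hence everywhere. Thus for every $s$
$$H\cong H^1(X_s)=\bigoplus_{E\subset X_s}H^1(E),$$
where $E$ runs through the components of $X_s$. This decomposition is
orthogonal for the nondegenerate alternating form
$\langle e,e'\rangle=\varphi^*(e\cup e')\cdot\Phi$. The form pairs
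$H_{\chi,\alpha}$ perfectly with $H_{\bar\chi,\bar\alpha}$ and trivially with
the other summands.

Let $\theta\in\NS(A)\otimes\Q$ be the ample class that pulls back to the
principal polarization on the jacobian of a smooth fiber. In cohomology,
$\theta=\frac12\sum e_i\cup e_i^*$, where $(e_i)$ is any basis of $H$ and
$(e_i^*)$ is the dual basis, normalized by $\langle e_i,e_i^*\rangle=1$. The
map $a\mapsto a^*\theta$ extends to a quadratic map
$$\End(A)\otimes\R\to\NS(A)\otimes\R.$$
By continuity its values are nef.

For each pair $(\chi,\alpha)$ that occurs in $H$, let
$\epsilon\in\R[\delta,\pi]$ be the idempotent that projects $H$ onto
$H_{\chi,\alpha}\oplus H_{\bar\chi,\bar\alpha}$. Put
$D_{\chi,\alpha}=\varphi^*\epsilon^*\theta$. This is a nef real divisor class
on $X$. In cohomology,
$$D_{\chi,\alpha}=\sum\varphi^*(e_i\cup e_i^*),$$
where now $(e_i)$ is a basis of $H_{\chi,\alpha}$ and $(e_i^*)$ is the dual
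basis of $H_{\bar\chi,\bar\alpha}$. It follows that $D_{\chi,\alpha}$ is
$\delta$-invariant and that
\begin{equation}
\label{sum}
D_{\chi,\alpha}\cdot\Phi=\dim(H_{\chi,\alpha})>0,\qquad
\sum_{\chi,\alpha}D_{\chi,\alpha}=2\varphi^*\theta .
\end{equation}

Let $O$ be the sum of the curves in a $\delta$-orbit of components of a
singular fiber, and let $H_O=\bigoplus_{E\subset O}H^1(E)$ be the
corresponding summand of $H$. The orthogonal projection onto $H_O$ commutes
with $\delta$ and $\pi$, and $D_{\chi,\alpha}\cdot O$ is its trace on
$H_{\chi,\alpha}$. Therefore
\begin{equation}
\label{deg}
D_{\chi,\alpha}\cdot O=\dim(H_O\cap H_{\chi,\alpha}).
\end{equation}
The operators $\delta^i\pi^j$ have integer traces on $H$ and on $H_O$,
because they come from endomorphisms of abelian varieties. So the dimensions
in (\ref{sum}) and (\ref{deg}) do not change when $(\chi,\alpha)$ is replaced
by $(\sigma\chi,\sigma\alpha)$ with $\sigma\in\Gal(\overline{\Q}/\Q)$.

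We claim that
\begin{equation}
\label{conj}
D_{\sigma\chi,\sigma\alpha}\equiv D_{\chi,\alpha}+c\,\Phi
\end{equation}
for some $c\in\R$, where $\equiv$ denotes numerical equivalence. Let $Z$ be
the difference of the two classes. It is $\delta$-invariant, so it is
represented by a real combination of divisors of the form
$\sum_i\delta^i\Gamma$. On the generic fiber each such divisor is pulled
back from $\PP^1$. Since $Z\cdot\Phi=0$, the class $Z$ is represented by a
real combination of components of fibers. By (\ref{deg}) and
$\delta$-invariance, $Z$ has degree $0$ on every component of every fiber.
By Zariski's lemma, $Z$ is a multiple of $\Phi$. This proves (\ref{conj}).

Now suppose that $\pi\notin\Q[\delta]$. The number of pairs $(\chi,\alpha)$
that occur in $H$ equals $\dim_{\Q}\Q[\delta,\pi]$, which exceeds $N-1$. So
some $\chi$ occurs with at least two values of $\alpha$. By Galois
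conjugation, the same holds for every $\chi$.

Let $(\chi,\alpha)$ and $(\chi,\beta)$ occur, with $\alpha\ne\beta$. Then
$\alpha\bar\beta\ne q$. By Lemma \ref{van}, products of classes from
$H_{\chi,\alpha}$ and $H_{\bar\chi,\bar\beta}$ vanish on $X$. Hence
$$D_{\chi,\alpha}\cdot D_{\chi,\beta}=0.$$
Both classes are nef and numerically nonzero. By the Hodge index theorem,
they are numerically proportional and have self-intersection $0$.

So every $D_{\chi,\alpha}$ has self-intersection $0$. Squaring (\ref{conj})
and using (\ref{sum}), we get $c=0$. The Galois group permutes the $\chi$
transitively, so all the classes $D_{\chi,\alpha}$ are numerically
proportional. By (\ref{sum}),
$$\varphi^*\theta\cdot\varphi^*\theta=0.$$
This is impossible, because $\theta$ is ample and $\varphi$ is generically
finite. Hence $\pi\in\Q[\delta]$.
\end{proof}

\end{document}
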